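\documentclass{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Flat free boundaries without ellipticity]{Lipschitz regularity of flat free boundaries for Alt--Caffarelli functionals without ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider minimizers of the one-phase Alt--Caffarelli functional with a convex integrand of $p$-growth. The integrand need not be differentiable, and its modulus of convexity is only subject to a $\log\log$ condition. We prove that flat free boundaries are Lipschitz and that the singular set has dimension less than $n-1$. This covers the orthotropic $p$-Laplacian for all $1<p<\infty$. We also show that, in this class, flat free boundaries need not be $C^1$.
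\end{abstract}

\maketitle

\section{Introduction and main results}

This paper deals with the one-phase Bernoulli problem for a convex energy on which no ellipticity is imposed. To be precise, we consider nonnegative local minimizers of
\begin{equation}\label{J}
J(u;\Omega)=\int_\Omega \big(G(\nabla u)+Q(x)\chi_{\{u>0\}}\big)\,dx,
\end{equation}
and their free boundary $F(u):=\partial\{u>0\}\cap\Omega$. Here $\Omega\subset\R^n$ is open, $n\ge2$, $G$ is convex and
\begin{equation}\label{growth}
\lambda|\xi|^p\le G(\xi)\le\Lambda|\xi|^p,\qquad \lambda\le Q\le\Lambda,\qquad [Q]_{C^{0,\beta}(\Omega)}\le\Lambda,
\end{equation}
with $1<p<\infty$, $0<\beta\le1$ and $0<\lambda\le\Lambda$.

For $G(\xi)=|\xi|^2$, Alt and Caffarelli \cite{AC} proved that flat free boundaries are smooth, and hence that $F(u)$ is regular outside an $\cH^{n-1}$-null set. Their theory was carried over to quasilinear uniformly elliptic energies in \cite{ACF}, to the $p$-Laplacian in \cite{DP} and to Orlicz growth in \cite{MW}. See also \cite{LT}. Approaches through viscosity solutions are due to Caffarelli \cite{C1,C2} and De Silva \cite{D}.

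The work closest to ours is the recent paper of De Rosa, Neumayer and Yu \cite{DNY}. They treat the $p$-Laplacian, and anisotropic integrands with $\Lambda^{-1}I\le D^2G\le\Lambda I$ whose Hessian is H\"older continuous on a suitable annulus. In these cases they show that the singular set has codimension greater than two.

In all these works the equation is uniformly elliptic near the gradient of a half-plane solution, and the proofs depend on this fact. Several natural energies lack this property. One is the orthotropic energy $G(\xi)=\sum_i|\xi_i|^p$, whose Hessian degenerates or blows up on all the coordinate hyperplanes when $p\ne2$. Even its interior regularity is delicate, see \cite{BB,BBLV}. Others are integrands with corners, and the effective integrands of periodic $p$-Dirichlet energies, for which the cell formula provides a modulus of convexity but no evident bound on second derivatives. For quadratic energies in periodic media we refer to \cite{Fe}.

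To our knowledge, it was open whether the free boundaries of such energies are locally graphs near almost every point. We show that they are. Besides \eqref{growth}, we only assume that
\begin{equation}\label{convex}
\frac{G(\xi)+G(\zeta)}2-G\Big(\frac{\xi+\zeta}2\Big)\ge M^p\,\omega\Big(\frac{|\xi-\zeta|}M\Big)
\quad\text{if } M\ge1,\ |\xi|,|\zeta|\le M,
\end{equation}
where $\omega:[0,2]\to[0,1/e]$ is nondecreasing, vanishes only at $0$, and satisfies
\begin{equation}\label{loglog}
\int_0^1\log\log\frac1{\omega(t)}\,dt<\infty .
\end{equation}
Any power is admissible, and so is $\omega(t)=\exp(-\exp(t^{-1/2}))$. Examples are checked in the Appendix.

Our main result reads as follows (minimizers are defined in Section \ref{s2}).

\begin{thm}[Flatness implies Lipschitz]\label{main1}
Assume \eqref{growth}--\eqref{loglog} and let $0<\eta\le1$. There is $\bar\ep>0$ such that, if $u$ is a minimizer in $B_1$ and for some $\alpha>0$
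\begin{equation}\label{flat}
\alpha(x_n-\bar\ep)^+\le u(x)\le\alpha(x_n+\bar\ep)^+,\qquad x\in B_1,
\end{equation}
then $\{u>0\}$ coincides in $B_{1/2}$ with the epigraph $\{x_n>\phi(x')\}$ of a function $\phi$ with Lipschitz constant at most $\eta$.
\end{thm}

Let $S_\eta(u)$ be the set of points of $F(u)$ that have no neighborhood in which $\{u>0\}$ is, after a rotation, the epigraph of an $\eta$-Lipschitz function. It is closed in $\Omega$.

\begin{thm}[Partial regularity]\label{main2}
Assume \eqref{growth}--\eqref{loglog} and let $u$ be a minimizer in $\Omega$. Then $u$ is locally Lipschitz and $F(u)$ has locally finite $\cH^{n-1}$ measure. For every $0<\eta\le1$ there is $\vartheta>0$ such that
$$\dim_{\cH}S_\eta(u)\le n-1-\vartheta .$$
\end{thm}

The constants $\bar\ep$ and $\vartheta$ depend only on $n,p,\lambda,\Lambda,\beta,\omega$ and $\eta$. In contrast with the elliptic theory, Lipschitz cannot be replaced by $C^1$ in Theorem \ref{main1}.

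\begin{thm}[Flatness does not imply $C^1$]\label{main3}
Let $n\ge5$ and $Q\equiv1$. There is an integrand $G$, with $|\xi|^2\le G(\xi)\le2|\xi|^2$ and $G-\frac12|\xi|^2$ convex, with the following property. For every $\bar\ep>0$ there is a minimizer in $\R^n$ that satisfies \eqref{flat} in suitable orthonormal coordinates, and whose free boundary is a cone with vertex at $0$ different from a hyperplane.
\end{thm}

This example is built on the interior one of Mooney \cite{Mo}. See \cite{DS} for the interior problem in the plane. Some strict convexity is needed in Theorem \ref{main1} (Remark \ref{crystal}), but we do not claim that \eqref{loglog} or the dimension bound is optimal.

Since there is no linearized problem, the proof of Theorem \ref{main1} does not improve the flatness. We compare $u$ with a lower envelope $v$ whose gradient lies in a truncated cone, and we show that the set $\{v<u\}$ disappears as the cone is slowly opened. The envelope is a variational supersolution, so its translates in the direction $e_n$ define a one-sided calibration. This bounds the measure of the set where $\nabla u$ leaves a slightly larger cone, and an iteration of De Giorgi type concludes.

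Let us point out the two difficulties caused by the free boundary. First, $J$ is not convex, and $u$ is not known to be monotone, so the hodograph transform \cite{KN} cannot be applied to $u$. We apply it to $v$ only. Second, to make this transform bi-Lipschitz, the envelope has to involve vertical translates of $u$, which do not satisfy the free boundary condition. We show that they are active only away from their own free boundaries.

Several ingredients are classical. Cones of monotonicity and envelopes of translates come from \cite{C1,C2}. Calibration by a field of extremals goes back to Weierstrass and Hilbert, see \cite{ABD} for a modern use. The covering argument is of the kind used for Lipschitz truncations \cite{AF}. Condition \eqref{loglog} enters as in Domar's proof \cite{Do} of Levinson's $\log\log$ theorem.

The plan of the paper is the following. Section \ref{s2} fixes the notation and recalls known results. In Section \ref{s3} we introduce the envelopes, and in Section \ref{s4} we prove the basic energy inequality. The iteration is carried out in Section \ref{s5}. In Section \ref{s6} we obtain Lipschitz continuity, nondegeneracy and density estimates. The three theorems are proved in Section \ref{s7}. An Appendix contains a selection lemma and the examples.

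\section{Basic definitions, notation and preliminaries}\label{s2}

\noindent{\it Notation.} We write $x=(x',x_n)$, $u_n=\partial_{x_n}u$ and $B_r^+=B_r\cap\{x_n>0\}$, and $B'_r$ is a ball in $\R^{n-1}$. Constants depending only on $n,p,\lambda,\Lambda,\beta,\omega$ are called universal and denoted by $c,C$. The subdifferential of $G$ is $\partial G$, and $G'(\zeta;\xi)$ is its one-sided derivative at $\zeta$ in the direction $\xi$. Conditions \eqref{growth}--\eqref{loglog} are assumed throughout.

\begin{defn}
A nonnegative $u\in W^{1,p}_{\rm loc}(\Omega)$ is a {\it minimizer} in $\Omega$ if $J(u;D)\le J(g;D)$ whenever $D\subset\subset\Omega$ is open and $g-u\in W^{1,p}_0(D)$. A function of any sign is {\it $G$-harmonic} if it has the same property for the functional $\int G(\nabla u)$.
\end{defn}

Our assumptions are preserved by rotations, by the rescalings $u(x_0+rx)/r$ with $r\le1$, and by the change $G\mapsto M^{-p}G(M\,\cdot)$ with $M\ge1$. By \eqref{growth} and convexity, $G$ is universally Lipschitz on bounded sets. By \eqref{convex}, it is strictly convex and
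\begin{equation}\label{breg}
G(\xi)-G(\zeta)-a\cdot(\xi-\zeta)\ge\omega(|\xi-\zeta|/L)
\end{equation}
whenever $L\ge1$, $|\xi|,|\zeta|\le L$ and $a\in\partial G(\zeta)$.

Let $u$ be a minimizer. Compare it with $u\mp\varphi(u-k)^\pm$, where $k\in\R$ and $\varphi$ is a cutoff function. The usual hole-filling argument \cite[Chapters 6, 7]{G} gives, for concentric balls $B_r\subset B_R\subset\subset\Omega$,
\begin{equation}\label{DG}
\int_{B_r}|\nabla(u-k)^\pm|^p\le C\int_{B_R}\Big(\frac{(u-k)^\pm}{R-r}\Big)^p+C\big|B_R\cap\{(u-k)^\pm>0,\ u=0\}\big| .
\end{equation}
We will use the following two known results.

\begin{thm}[De Giorgi; DiBenedetto--Trudinger \cite{DT}]\label{harnack}
If $u\ge0$ satisfies \eqref{DG} in $\Omega$, then $u$ is continuous and
$$\sup_{B_r(x)}u\le C\Big(\inf_{B_r(x)}u+r\Big)\quad\text{whenever } B_{2r}(x)\subset\Omega .$$
If \eqref{DG} holds without its last term, the summand $r$ can be omitted.
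\end{thm}

In particular $\{u>0\}$ is open, and a minimizer is $G$-harmonic there.

\begin{thm}[Fonseca--Fusco \cite{FF}]\label{FF}
If $f$ is convex and $0\le f(\xi)\le K|\xi|^p$ for some $K$, then local minimizers of $\int(|\nabla u|^p+f(\nabla u))$ are locally Lipschitz.
\end{thm}

\section{Envelopes of a minimizer}\label{s3}

In Sections \ref{s3}--\ref{s5} we treat two situations at once. The first one will give the Lipschitz estimate, and with it the hypotheses of the second. Each comes with a set $P$, a number $\gamma>0$ and closed convex sets $\cC_t$, $1\le t\le2$. We put
$$m_t(h)=\inf_{\xi\in\cC_t}\xi\cdot h .$$

\noindent{\bf Case (I).} The function $u$ is $G$-harmonic in $B_2$, $1$-Lipschitz, and $|u|\le\ep$. We set $P=B_2$, $L=c_0=1$, $\gamma=1/4$ and $\cC_t=\overline B_{t/4}$. Thus $m_t(h)=-t|h|/4$.

\smallskip

\noindent{\bf Case (II).} The function $u$ is an $L$-Lipschitz minimizer in $B_2$, and $P=\{u>0\}$. For constants $0<c_0\le1\le L$ and every ball $B_r(x)\subset B_2$,
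\begin{equation}\label{nondeg}
\sup_{B_r(x)}u\ge c_0r\ \text{ if } x\in\overline P,\qquad u(x)\ge c_0r\ \text{ if } B_r(x)\subset P .
\end{equation}
Moreover $\alpha(x_n-\ep)^+\le u\le\alpha(x_n+\ep)^+$ in $B_2$, with $c_0/2\le\alpha\le2L$. Given $0<\eta\le1$, we set $\kappa=c_0/4$, $\gamma=\eta\kappa/8$ and
$$\cC_t=\{\xi_n\ge\kappa/t,\ |\xi'|\le\tfrac{t\eta}2\xi_n\},\qquad \Gamma_t=\{h_n\ge\tfrac{t\eta}2|h'|\}.$$
Thus $m_t(h)=\frac\kappa t(h_n-\frac{t\eta}2|h'|)\ge0$ on $\Gamma_t$, and $m_t=-\infty$ elsewhere.

\smallskip

In these three sections constants may also depend on $L,c_0,\eta$, and $\ep$ is small in terms of them. In both cases $m_t$ is superadditive, and one checks directly that
\begin{equation}\label{nest}
\cC_t+\overline B_{\gamma\delta}\subset\cC_{t+\delta},\qquad\text{hence}\qquad m_t(h)\ge m_{t+\delta}(h)+\gamma\delta|h| .
\end{equation}
For $x\in\overline B_2$ we define
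\begin{equation}\label{env}
w_t(x)=\min\{u(x+h)-m_t(h):\ x+h\in\overline B_2\}.
\end{equation}
We let $v_t=w_t$ in Case (I) and $v_t=w_t^+$ in Case (II). The functions $w_t$ increase with $t$, and $w_t\le v_t\le u$. By superadditivity,
\begin{equation}\label{cone}
w_t(x+h)\ge w_t(x)+m_t(h).
\end{equation}

\begin{lem}\label{basic}
In $P\cap B_{3/2}$ the function $w_t$ is $L$-Lipschitz and $u-w_t\le4L\ep$. The function $v_t$ is $L$-Lipschitz in $B_{3/2}$. There, $\nabla v_t\in\cC_t$ a.e.\ in Case (I), and a.e.\ on $\{v_t>0\}$ in Case (II).
\end{lem}

\begin{proof}
For $x\in P$ we have
$$u(x+h)-m_t(h)\ge u(x)-4L\ep+\gamma|h| .$$
This is clear in Case (I). In Case (II) we may take $h\in\Gamma_t$, and we use
$$u(x)\le\alpha(x_n+\ep),\qquad u(x+h)\ge\alpha(x_n+h_n-\ep),\qquad m_t(h)\le\kappa h_n,$$
together with $\alpha\ge2\kappa$ and $h_n\ge\eta|h|/3$.

Hence $u-w_t\le4L\ep$ in $P$, and the minimum in \eqref{env} is attained with $|h|<1/2$. For $x\in P\cap B_{3/2}$, using this $h$ at another point $z\in B_{3/2}$ gives $w_t(z)\le w_t(x)+L|z-x|$. If instead $x\notin P$, then $v_t(x)=0$ and $v_t(z)\le u(z)\le L|z-x|$. The Lipschitz bounds follow. Finally, \eqref{cone} gives $\nabla w_t\cdot h\ge m_t(h)$ for all $h$ at points of differentiability, that is, $\nabla w_t\in\cC_t$.
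\end{proof}

The quantity to be iterated is
$$N(t,R)=|P\cap B_R\cap\{w_t<u\}| .$$
Until Lemma \ref{decay} we fix $1\le t<t+3\delta\le2$ and $1/2\le r<R\le1$, and we put $d=R-r$. We assume that, for some $s>0$,
\begin{equation}\label{small}
u-w_t\le s\ \text{ in }P\cap B_R,\qquad \ell:=\frac s{\gamma\delta}\le\frac d8 .
\end{equation}
Let $x\in P\cap B_R$ and $\tau\ge t+\delta$, and let $h$ be optimal for $w_\tau(x)$. By \eqref{nest},
$$u(x)-s\le u(x+h)-m_t(h)\le w_\tau(x)-\gamma\delta|h|\le u(x)-\gamma\delta|h| .$$
Therefore
\begin{equation}\label{short}
|h|\le\ell .
\end{equation}
We write $w,v,m,\Gamma$ for $w_{t+\delta},v_{t+\delta},m_{t+\delta},\Gamma_{t+\delta}$. In Case (I) we set $J^+(g)=\int_{B_R}G(\nabla g)$. In Case (II), $J^+$ is $J(\cdot\,;B_R)$ with $Q$ replaced by $Q^+=Q+\Lambda(2\ell)^\beta$.

\begin{lem}[The envelope is a supersolution]\label{super}
If $\psi\ge v$ is Lipschitz and $\psi-v$ has compact support in $B_R$, then $J^+(v)\le J^+(\psi)$.
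\end{lem}

\begin{proof}
We use the following scheme. Given $L$-Lipschitz functions $g_i\ge v$, set
$$\psi_0=\psi,\qquad\psi_i=\min(\psi_{i-1},g_i),\qquad O_i=\{\psi_{i-1}>g_i\}\subset\subset B_R .$$
The $\psi_i$ are uniformly Lipschitz and decrease to $\min(\psi,\inf_ig_i)$. If $J^+(\psi_i)\le J^+(\psi_{i-1})$ for all $i$, lower semicontinuity gives $J^+(\min(\psi,\inf_i g_i))\le J^+(\psi)$.

In Case (I) take $g_i=u(\cdot+h_i)-m(h_i)$, with $\{h_i\}$ dense in $\overline B_\ell$. Then $\inf_i g_i=v$ in $B_R$ by \eqref{short}. Comparing the $G$-harmonic function $g_i$ with $\max(g_i,\psi_{i-1})$ gives the required inequality. Case (II) takes two steps.

\smallskip

{\it Step 1: Exact translates.} Take $g_i=u(\cdot+h_i)$, with $\{h_i\}$ dense in $\Gamma\cap\overline B_{2\ell}$. Since $m\ge0$ on $\Gamma$, we have $g_i\ge v$. Comparison of $g_i$ with $\max(g_i,\psi_{i-1})$ yields
$$\int_{O_i}G(\nabla g_i)\le\int_{O_i}G(\nabla\psi_{i-1})+\int_{O_i\cap\{g_i=0\}}Q(x+h_i)\,dx .$$
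As $Q(\cdot+h_i)\le Q^+$, we get $J^+(\psi_i)\le J^+(\psi_{i-1})$. We may therefore assume that
$$\psi\le\bar v:=\min\{u(\cdot+h):h\in\Gamma\cap\overline B_{2\ell}\}.$$

{\it Step 2: Vertical translates.} Suppose that $\bar v(x)>0$ and $h\in B_\ell\cap\operatorname{int}\Gamma$. The ball with center $h$ and radius $\frac12(h_n-\frac{(t+\delta)\eta}2|h'|)$ lies in $\Gamma\cap B_{2\ell}$, so its translate by $x$ lies in $P$. By \eqref{nondeg} and $c_0=4\kappa$,
\begin{equation}\label{away}
u(x+h)\ge2m(h)>0 .
\end{equation}
Now take $g_i=(u(\cdot+h_i)-m(h_i))^+$, with $\{h_i\}$ dense in $B_\ell\cap\operatorname{int}\Gamma$. Then $\inf_i g_i=v$ in $B_R$. Indeed, this follows from \eqref{short} in $P$, and both sides vanish outside $P$.

On $O_i$ we have $\bar v\ge\psi_{i-1}>0$, so \eqref{away} gives $g_i=u(\cdot+h_i)-m(h_i)>0$. Hence $u(\cdot+h_i)+(\psi_{i-1}-g_i)^+$ has the same positivity set as $u(\cdot+h_i)$, and its gradient on $O_i$ is $\nabla\psi_{i-1}$. By minimality, $\int_{O_i}G(\nabla g_i)\le\int_{O_i}G(\nabla\psi_{i-1})$. Thus $J^+(\psi_i)\le J^+(\psi_{i-1})$, and the scheme applies.
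\end{proof}

\section{A Caccioppoli type inequality}\label{s4}

In this section we estimate the measure of the set
$$\cB=\{x\in P\cap B_{r+d/4}:\ \nabla u(x)\notin\cC_{t+2\delta}\}.$$

\begin{lem}\label{cacc}
Assume \eqref{small}. Then
$$\omega(\gamma\delta/L)\,|\cB|\le C\Big(\ell^\beta+\frac sd\Big)N(t,R).$$
\end{lem}

\begin{proof}
For $r+d/4\le\rho\le r+d/2$ let
$$V=v+(|x|-\rho)^+,\qquad O=\{x\in B_R:V<u\}.$$
Then $O\subset P\cap\{w_t<u\}$, and $O\subset B_{\rho+s}\subset B_{R-d/4}$ by \eqref{small}. On $(P\cap B_\rho)\setminus O$ we have $u=v$, so $\nabla u\in\cC_{t+\delta}$ a.e.\ there. Thus $\cB\subset O$ up to a null set. We will show that
\begin{equation}\label{goal}
\omega(\gamma\delta/L)\,|\cB|\le C|O\setminus B_\rho|+C\ell^\beta N(t,R).
\end{equation}
A point $x$ belongs to $O\setminus B_\rho$ only if $|x|-s<\rho\le|x|$. So the lemma follows by averaging \eqref{goal} in $\rho$.

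\smallskip

{\bf Case (I).} By Lemmas \ref{super} and \ref{select}, there is a measurable $a\in\partial G(\nabla v)$ such that $\int a\cdot\nabla\varphi\ge0$ for all Lipschitz $\varphi\ge0$ with compact support in $B_R$. Put
$$E(g)=G(\nabla g)-G(\nabla v)-a\cdot(\nabla g-\nabla v).$$
The choice $\varphi=(u-V)^+$ and the minimality of $u$ give $\int_OE(u)\le\int_OE(V)$. By \eqref{breg} and \eqref{nest}, $E(u)\ge\omega(\gamma\delta/L)\chi_{\cB}$. Since $E(V)\le C$, and $E(V)=0$ in $B_\rho$, we obtain \eqref{goal}.

\smallskip

{\bf Case (II).} We divide the argument into four steps.

\smallskip

{\it Step 1: Domain variations of $v$.} By \eqref{cone}, $v$ is nondecreasing in the directions of $\Gamma$. In the cylinder $\{|x'|\le1,\ |x_n|\le1\}$ it vanishes for $x_n\le-\ep$, and by Lemma \ref{basic} it is positive for $x_n\ge1/2$. Hence $\{v>0\}=\{x_n>W(x')\}$ in this cylinder, with $W$ Lipschitz. Set
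$$A=B_R\cap\{v>0\},\qquad q(x')=Q^+(x',W(x')).$$

Let $\varphi\ge0$ be Lipschitz with compact support in $B_R$. For small $\theta>0$ the map $\Phi(x)=x-\theta\varphi(x)e_n$ is bi-Lipschitz, and $v\circ\Phi^{-1}\ge v$. The positivity set of $v\circ\Phi^{-1}$ is $\{x_n>W-\theta\varphi(x',W)\}$, and
$$\int_{B_R}G(\nabla(v\circ\Phi^{-1}))=\int_AG\Big(\nabla v+\frac{\theta v_n\nabla\varphi}{1-\theta\varphi_n}\Big)(1-\theta\varphi_n).$$
We apply Lemma \ref{super} and differentiate at $\theta=0^+$. Since $\int q\,\varphi(x',W)\,dx'=-\int_Aq\varphi_n$,
$$\int_A\big[G'(\nabla v;v_n\nabla\varphi)-(G(\nabla v)+q)\varphi_n\big]\ge0 .$$
By Lemma \ref{select} there is a Borel field $a\in\partial G(\nabla v)$ on $A$ such that, for all these $\varphi$,
\begin{equation}\label{EL}
\int_A\big[v_n\,a\cdot\nabla\varphi-(G(\nabla v)+q)\varphi_n\big]\ge0 .
\end{equation}
We put $b=G(\nabla v)+q-a\cdot\nabla v$. Note that $|a|+|b|\le C$.

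\smallskip

{\it Step 2: The calibration.} The map $T(x)=(x',v(x))$ is Lipschitz and injective on $A$, with Jacobian $v_n\in[\kappa/2,L]$. We denote points of the target by $(x',y)$. Let $\hat a=a\circ T^{-1}$ and $\hat b=b\circ T^{-1}$ on $T(A)$, extended by zero, and let
$$K=\{(x',y):\ x\in O,\ v(x)\le y\le u(x)\}.$$
We claim that, for all small $\sigma>0$,
\begin{equation}\label{cover}
B_\sigma(z)\cap\{y>0\}\subset T(A\cap B_{R-d/8})\quad\text{for every } z\in K .
\end{equation}

Let $z=(x',y)$, with $x$ as in the definition of $K$. Let $(\tilde x',\tilde y)\in B_\sigma(z)$ with $\tilde y>0$, and put $x^\pm=(\tilde x',x_n\pm\ell/2)$. Since $\kappa\ell\ge24s$, both $m(x^+-x)$ and $m(x-x^-)$ are at least $\frac\kappa2(\frac\ell2-\sigma)\ge s+\sigma$. By \eqref{cone} and \eqref{small},
\begin{equation}\label{updown}
w(x^+)\ge u(x)+\sigma,\qquad w(x^-)\le v(x)-\sigma .
\end{equation}
So $v(x^-)<\tilde y<v(x^+)$, and $v$ takes the value $\tilde y$ on the segment $[x^-,x^+]\subset B_\ell(x)\subset B_{R-d/8}$. This proves \eqref{cover}.

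Let $f\in C_c^\infty(B_\sigma(z))$ with $f\ge0$ and $z\in K$. Let $\varphi$ be the product of $f(x',v(x))$ with a cutoff function in $B_R$ that equals $1$ on $B_{R-d/8}$. By \eqref{cover} and injectivity, $\varphi=f\circ T$ on $A$. Inserting $\varphi$ in \eqref{EL} and changing variables, we find
$$\int(\hat a'\cdot\nabla_{x'}f-\hat b\,\partial_yf)\,dx'dy\ge0 .$$
Let $a_\sigma,b_\sigma$ be the convolutions of $\hat a,\hat b$ with a mollifier supported in $B_\sigma\cap\{y>0\}$. They vanish for $y\le0$, and the last inequality says that
\begin{equation}\label{div}
\partial_yb_\sigma-\dv_{x'}a'_\sigma\ge0\quad\text{on }K .
\end{equation}

{\it Step 3: Comparison of $u$ and $V$.} The field $\chi_O(x)\int_{V(x)}^{u(x)}a_\sigma(x',y)\,dy$ is Lipschitz with compact support, so its divergence has integral zero. With the notation
$$I_\sigma(g)=a_\sigma(x',g)\cdot\nabla g+b_\sigma(x',g),$$
this fact and \eqref{div} give
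$$\int_O\big(I_\sigma(u)-I_\sigma(V)\big)=\int_O\int_{V(x)}^{u(x)}(\partial_yb_\sigma-\dv_{x'}a'_\sigma)\,dy\,dx\ge0 .$$
Set $E_\sigma(g)=G(\nabla g)+q\chi_{\{g>0\}}-I_\sigma(g)$. Since $J(u;O)\le J(V;O)$, we deduce that
\begin{equation}\label{comp}
\int_OE_\sigma(u)\le\int_OE_\sigma(V)+\int_{O\cap\{V=0\}}(q-Q).
\end{equation}
If $x\in O$ and $V(x)=0$, then $v(x)=0<v(x+\frac\ell2e_n)$ by \eqref{updown}. Thus $|x_n-W(x')|\le\ell$, and the last integral is at most $C\ell^\beta N(t,R)$.

\smallskip

{\it Step 4: Passage to the limit.} The functions $E_\sigma(u)$ and $E_\sigma(V)$ are bounded by $C$. Let $x\in O$ be a point of differentiability of $u$, and let $\sigma<u(x)$. By \eqref{cover}, $E_\sigma(u)(x)$ is an average of the quantities
$$G(\nabla u(x))-G(\nabla v(\tilde x))-a(\tilde x)\cdot(\nabla u(x)-\nabla v(\tilde x))+q(x')-q(\tilde x')$$
over points $\tilde x\in A$ with $|\tilde x'-x'|<\sigma$. As $q$ is continuous and $\nabla v\in\cC_{t+\delta}$ a.e.\ in $A$, \eqref{breg}, \eqref{nest} and Fatou's lemma give
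$$\liminf_{\sigma\to0}\int_OE_\sigma(u)\ge\omega(\gamma\delta/L)\,|\cB| .$$

In $B_\rho$ we have $V=v$. Now $E_\sigma(v)=0$ a.e.\ on $\{v=0\}$, while on $A$
$$E_\sigma(v)=\big((\hat a-a_\sigma)\circ T\big)\cdot\nabla v+(\hat b-b_\sigma)\circ T .$$
This tends to zero in $L^1(A)$, because the Jacobian of $T$ is bounded below. Hence $\limsup_{\sigma\to0}\int_OE_\sigma(V)\le C|O\setminus B_\rho|$, and \eqref{comp} yields \eqref{goal}.
\end{proof}

\section{Improvement of contact}\label{s5}

We now show that the set where $u$ differs from its envelope shrinks when $t$ increases. An iteration will then make it disappear.

\begin{lem}[Improvement of contact]\label{decay}
Assume \eqref{small}. Then
$$N(t+3\delta,r)\le\frac{C\,s^\beta}{d\,\delta^{n+2}\,\omega(\gamma\delta/L)}\,N(t,R).$$
\end{lem}

\begin{proof}
By Lemma \ref{cacc}, it suffices to prove that $N(t+3\delta,r)\le C\delta^{-n-1}|\cB|$. Let $x\in P\cap B_r$ with $w_{t+3\delta}(x)<u(x)$. By \eqref{short} there is $h$ such that
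$$0<|h|\le\ell,\qquad u(x+h)-u(x)<m_{t+3\delta}(h).$$
By the Vitali covering lemma, we only need to show that
\begin{equation}\label{dens}
|\cB\cap B_{2|h|}(x)|\ge c\,\delta^{n+1}|h|^n .
\end{equation}

Let $\theta=\gamma\delta/(8L)$. In Case (I) put $x_1=x$. In Case (II) use \eqref{nondeg} to choose $x_1\in\overline B_{\theta|h|}(x)$ with $u(x_1)\ge c_0\theta|h|$. Let $D\subset B_{2\theta|h|}(x)$ be the ball with center $x_1$ and radius $c_0\theta|h|/(2L)$. For $z\in D$ consider
$$f_z(\tau)=u(z+\tau h)-\tau\,m_{t+2\delta}(h),\qquad0\le\tau\le1 .$$
The points $z+\tau h$ lie in $B_{2|h|}(x)\subset B_{r+d/4}$. Let $\tau_z$ be the first $\tau$ with $z+\tau h\notin P$, or $\tau_z=1$ if there is none.

By \eqref{nest} and the Lipschitz bound, $f_z(0)-f_z(1)\ge\gamma\delta|h|/2$. If the segment leaves $P$, we are in Case (II) and $m_{t+2\delta}(h)\ge0$. Then $f_z(0)-f_z(\tau_z)\ge u(z)\ge c_0\theta|h|/2$. In either event
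$$f_z(0)-f_z(\tau_z)\ge c\delta|h| .$$

For a.e.\ $z\in D$ and a.e.\ $\tau<\tau_z$ we have $f_z'(\tau)\ge-2L|h|$, and $f'_z(\tau)\ge0$ unless $z+\tau h\in\cB$. Hence $\int_0^1\chi_{\cB}(z+\tau h)\,d\tau\ge c\delta$. Integrating over $z\in D$ gives \eqref{dens}.
\end{proof}

\begin{prop}\label{key}
There is $\ep_0>0$ such that, in both Cases (I) and (II), if $\ep\le\ep_0$ then $\nabla u\in\cC_2$ a.e.\ in $P\cap B_{1/2}$.
\end{prop}

\begin{proof}
{\it Step 1: Choice of the parameters.} Let $\Theta=1+\beta/(2n)$. The function $\Psi(\delta)=\log\log(1/\omega(\gamma\delta/L))$ is nonnegative and nonincreasing on $(0,1)$, and it is integrable by \eqref{loglog}. So we can fix $j_0$ such that the numbers
$$\delta_j=|\{\Psi>(j+j_0)\log\Theta\}|+2^{-j}/12,\qquad j\ge0,$$
satisfy $\sum_j\delta_j\le1/3$. By monotonicity $\Psi(\delta_j)\le(j+j_0)\log\Theta$, that is,
\begin{equation}\label{omegaj}
\omega(\gamma\delta_j/L)\ge\exp(-\Theta^{j+j_0}).
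\end{equation}
Set $t_0=1$, $t_{j+1}=t_j+3\delta_j$, $r_j=\frac12+2^{-j-1}$ and $M_j=\exp(-C_*\Theta^j)$, with $C_*$ large. We claim that
\begin{equation}\label{ind}
N(t_j,r_j)\le M_j\quad\text{for all } j\ge1 .
\end{equation}

{\it Step 2: The inductive step.} Assume \eqref{ind} for some $j$. Put $r=r_{j+1}$ and $R=(r_j+r_{j+1})/2$, so that $d=2^{-j-3}$. Let $x\in P\cap B_R$ and
$$\rho=\min\{d,\ (u-w_{t_j})(x)/(2L)\}.$$
By Lemma \ref{basic}, $w_{t_j}<u$ in $P\cap B_\rho(x)$. This set has measure at least $c\rho^n$; in Case (II) this follows from \eqref{nondeg} and the Lipschitz bound. Thus $\rho\le CM_j^{1/n}$.

The quantity $\sup_j4^jM_j^{1/n}$ tends to zero as $C_*\to\infty$. For large $C_*$ we therefore have $\rho<d$, and \eqref{small} holds with $t=t_j$, $\delta=\delta_j$ and $s=CM_j^{1/n}$. Lemma \ref{decay} and \eqref{omegaj} give
$$N(t_{j+1},r_{j+1})\le\exp(C_1\Theta^j)\,M_j^{1+\beta/n},$$
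with $C_1$ independent of $j$ and $C_*$. The right hand side is at most $M_{j+1}$ if $C_*\ge2nC_1/\beta$.

\smallskip

{\it Step 3: Conclusion.} With $C_*$ fixed, apply Lemma \ref{decay} with $t=1$, $\delta=\delta_0$, $R=1$, $r=r_1$ and $s=4L\ep$. We get $N(t_1,r_1)\le C\ep^\beta\le M_1$ if $\ep\le\ep_0$. So \eqref{ind} holds, and $N(2,1/2)=0$. By continuity $u=w_2$ in $P\cap B_{1/2}$, and Lemma \ref{basic} concludes the proof.
\end{proof}

\section{Geometric regularity results}\label{s6}

In this section we use Case (I) to show that minimizers satisfy the hypotheses of Case (II). Once the gradient bound is known, the arguments follow the pattern of \cite{AC}.

\begin{lem}\label{grad}
If $u$ is bounded and $G$-harmonic in $B_r$, then $|\nabla u|\le C(1+r^{-1}\sup_{B_r}|u|)$ a.e.\ in $B_{r/2}$.
\end{lem}

\begin{proof}
Let $r=1$, and suppose first that $u$ is Lipschitz in $B_{3/4}$. Let $Z$ be the essential supremum of $(\frac34-|x|)|\nabla u(x)|$ over $B_{3/4}$. We may assume $Z\ge1$. Choose a Lebesgue point $x_0$ of $\nabla u$ with $d|\nabla u(x_0)|\ge3Z/4$, where $d=\frac34-|x_0|$. In $B_{d/4}(x_0)$ we have $|\nabla u|\le M:=4Z/(3d)$.

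The function $\tilde u(x)=8u(x_0+dx/8)/(Md)$ is as in Case (I), for the integrand $M^{-p}G(M\,\cdot)$ and with $\ep=6\sup|u|/Z$. Since $|\nabla\tilde u(0)|\ge9/16>1/2$, Proposition \ref{key} forces $\ep>\ep_0$. Thus $Z\le C\sup|u|$.

In general, for $0<\theta<1$ let $u_\theta$ minimize $\int_{B_{7/8}}(G(\nabla g)+\theta|\nabla g|^p)$ with the boundary values of $u$. By truncation $|u_\theta|\le\sup|u|$, and $u_\theta$ is locally Lipschitz by Theorem \ref{FF}. The new integrand satisfies our assumptions with $\Lambda+1$ in place of $\Lambda$, so the estimate holds for $u_\theta$ uniformly in $\theta$. Every weak limit of $u_\theta$ as $\theta\to0$ minimizes $\int G(\nabla g)$, and so equals $u$ by strict convexity.
\end{proof}

\begin{prop}\label{geom}
Let $u$ be a minimizer in $B_r(x)$ and $P=\{u>0\}$. The following hold with universal constants.
\begin{enumerate}
\item[(a)] $|\nabla u|\le C(1+u(x)/r)$ a.e.\ in $B_{r/2}(x)$.
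\item[(b)] The nondegeneracy properties \eqref{nondeg} hold.
\item[(c)] If $x\in F(u)$, then $|B_r(x)\cap P|\ge cr^n$ and $|B_r(x)\setminus P|\ge cr^n$.
\item[(d)] If $x\in F(u)$, then $cr^{n-1}\le\cH^{n-1}(F(u)\cap B_{r/8}(x))\le Cr^{n-1}$.
\end{enumerate}
Moreover, $P$ has locally finite perimeter and its reduced boundary is dense in $F(u)$.
\end{prop}

\begin{proof}
The continuity of $Q$ is not used here, so we may take $x=0$ and $r=1$.

(a) For $z\in P\cap B_{1/2}$ let $\rho=\min\{\dist(z,\{u=0\}),1/8\}$. By Theorem \ref{harnack}, $\sup_{B_\rho(z)}u\le C\rho$ if $\rho<1/8$, and $\sup_{B_\rho(z)}u\le C(1+u(0))$ in any case. Now apply Lemma \ref{grad} in $B_\rho(z)$.

(b) Suppose $\sup_{B_1}u\le s\le1$, and let $\mu(\rho)=|P\cap B_\rho|$. For $\rho<R\le1$ and $S=\sup_{B_R}u$, compare $u$ in $B_R$ with $\min\{u,2S(|x|-\rho)^+/(R-\rho)\}$. This gives
\begin{equation}\label{mu}
\mu(\rho)\le C(R-\rho)^{-p}\big(\sup_{B_R}u\big)^p\mu(R).
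\end{equation}
In particular $\mu(1/2)\le Cs^p$. If $R\le1/2$, (a) shows that $u\le C\mu(R)^{1/n}/(R-\rho)$ in $B_{(\rho+R)/2}$. Using \eqref{mu} with the radii $\rho$ and $(\rho+R)/2$, we obtain
$$\mu(\rho)\le C(R-\rho)^{-2p}\mu(R)^{1+p/n}.$$
The standard iteration gives $\mu(1/4)=0$ if $s$ is universally small. This proves the first property in \eqref{nondeg}. The second follows from the first and the homogeneous form of Theorem \ref{harnack}.

(c) The first bound follows from (a) and (b). If the second failed, there would be minimizers $u_j$ with $0\in F(u_j)$ and $|\{u_j=0\}|\to0$. By (a), a subsequence converges uniformly in $B_{1/2}$. The limit vanishes at $0$ and satisfies \eqref{DG} without the last term. By Theorem \ref{harnack} it vanishes in $B_{1/4}$, which contradicts (b).

(d) Let $\varphi$ be a cutoff function in $B_{1/2}$ that equals $1$ on $B_{1/4}$. Comparing $u$ with $(u-\tau\varphi)^+$ and using (a), we get $|\{0<u<\tau\}\cap B_{1/4}|\le C\tau$. By (a) and (c), any family of disjoint balls of small radius $\tau$ centered on $F(u)\cap B_{1/8}$ has at most $C\tau^{1-n}$ members. This gives the upper bound and the finiteness of the perimeter. The lower bound and the density of the reduced boundary follow from (c) and the relative isoperimetric inequality, see \cite{Ma}.
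\end{proof}

\begin{lem}\label{compact}
Let $u_j$ be minimizers in a ball, for data $G_j,Q_j$ that satisfy our assumptions with the same constants and the same $\omega$. If the $u_j$ are uniformly Lipschitz and converge uniformly to $u$, then $u$ is a minimizer for some data $G,Q$ in the same class.
\end{lem}

\begin{proof}
Along a subsequence, $G_j\to G$ and $Q_j\to Q$ locally uniformly, and \eqref{growth}, \eqref{convex} pass to the limit. Let $g=u$ outside a smaller concentric ball $B_r$. Let $\varphi$ be a cutoff function in $B_{r+\tau}$ that equals $1$ on $B_r$. Comparing $u_j$ with $g+(1-\varphi)(u_j-u)$ gives $J_j(u_j;B_r)\le J_j(g;B_r)+C\tau$ for large $j$. We let $j\to\infty$, using lower semicontinuity on the left, and then $\tau\to0$.
\end{proof}

\section{Regularity of the free boundary}\label{s7}

We are now ready to prove the results stated in the Introduction.

\begin{proof}[\bf Proof of Theorem \ref{main1}]
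For $|z'|<1/2$, the function $\tilde u(x)=8u((z',0)+x/8)$ is a minimizer in $B_4$, flat with $\ep=8\bar\ep$. It vanishes at $-\ep e_n$, so $\tilde u(0)\le C$ by Theorem \ref{harnack}. By Proposition \ref{geom}, $\tilde u$ is $L$-Lipschitz in $B_2$ and satisfies \eqref{nondeg}, with $L$ and $c_0$ universal. Evaluating at $e_n$, we find
$$c_0(1-\ep)\le\alpha(1+\ep),\qquad\alpha(1-\ep)\le L(1+\ep).$$
So we are in Case (II). If $8\bar\ep\le\ep_0$, Proposition \ref{key} gives
$$u_n\ge c_0/8,\quad|\nabla_{x'}u|\le\eta u_n\qquad\text{a.e.\ in }\{u>0\}\cap\{|x'|<1/2,\ |x_n|<1/16\}.$$
In this cylinder $u$ is therefore nondecreasing in every direction $h$ with $h_n\ge\eta|h'|$. Together with \eqref{flat}, this proves the theorem.
\end{proof}

For Theorem \ref{main2} we need to find flat balls. No Hopf lemma is available to classify blow-ups, and the next lemma takes its place.

\begin{lem}\label{flatball}
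Let $u$ be a minimizer in a ball $D$, with $F(u)\ne\emptyset$, and let $\ep>0$. There are a ball $\overline B_\rho(z)\subset D$ and a vector $\xi$ with $|\xi|\ge c_0$ such that
$$|u(x)-(\xi\cdot(x-z))^+|<\ep\rho\quad\text{in }\overline B_\rho(z).$$
\end{lem}

\begin{proof}
If the conclusion holds for a locally uniform limit of rescalings of $u$, it holds for $u$. So it suffices to reach a function $(\xi\cdot x)^+$ with $|\xi|\ge c_0$ by three successive limits. All of them will be minimizers, by Lemma \ref{compact}.

\smallskip

{\it Step 1.} Blow up at a point of the reduced boundary, with inner normal $e_n$. By De Giorgi's theorem \cite{Ma}, the rescaled positivity sets converge in $L^1_{\rm loc}$ to $\{x_n>0\}$. A limit $U$ of the rescaled functions is $L$-Lipschitz in $\R^n$, vanishes for $x_n\le0$, and is nontrivial by \eqref{nondeg}. In $\{x_n>0\}$ it satisfies \eqref{DG} without the last term, so it is positive there. Hence $U$ is $G$-harmonic in $\{x_n>0\}$ and $U\ge c_0x_n$.

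\smallskip

{\it Step 2.} By Lemma \ref{select} there is a bounded, divergence free field $a\in\partial G(\nabla U)$ in $\{x_n>0\}$. For $h\in\R^{n-1}\times\{0\}$ write $\Delta_hf=f(\cdot+h)-f$. Let $\varphi$ be a cutoff function equal to $1$ on $B_2$. The function $\varphi\Delta_hU$ is Lipschitz and vanishes on $\{x_n=0\}$, so it is an admissible test function for $\dv\Delta_ha=0$. By \eqref{breg},
$$\int_{B_2^+}\omega\Big(\frac{|\Delta_h\nabla U|}L\Big)\le\int_{\{x_n>0\}}\varphi\,\Delta_ha\cdot\Delta_h\nabla U\le L|h|\int_{\{x_n>0\}}|\Delta_ha||\nabla\varphi| .$$
The right hand side is $o(|h|)$, by continuity of translations in $L^1$. Let $U_{z,r}(x)=U(z+rx)/r$ for $z\in B_1'\times\{0\}$. By Fubini's theorem,
$$\int_{B_1'}\int_{B'_1}\int_{B_1^+}\omega\Big(\frac{|\Delta_h\nabla U_{z,r}|}L\Big)\,dx\,dh\,dz\le\frac{o(r)}r\longrightarrow0\quad\text{as } r\to0 .$$
So there are $z_j$ and $r_j\to0$ such that $\Delta_h\nabla U_{z_j,r_j}(x)\to0$ in measure on $B_1^+\times B_1'$. Let $U_0$ be a limit of these functions. For $h\in B_1'$, the function $\Delta_hU_0$ is constant in $B_1^+$ and vanishes on $\{x_n=0\}$. Thus $U_0$ depends only on $x_n$ in $B_1$.

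\smallskip

{\it Step 3.} A blow-up of $U_0$ at the origin is a minimizer $g(x_n)$ in $\R^n$, with $g(\tau)=0$ for $\tau\le0$ and $g(\tau)\ge c_0\tau$. Let $\bar g$ be obtained from $g$ by affine interpolation on a compact interval $I\subset(0,\infty)$. Compare $g$ with $g+\varphi(x')(\bar g-g)$, where $\varphi=1$ on $B'_R$, $\varphi=0$ outside $B'_{R+1}$ and $|\nabla\varphi|\le2$. Dividing by $R^{n-1}$ and letting $R\to\infty$, we get $\int_IG(g'e_n)\le\int_IG(\bar g'e_n)$. By Jensen's inequality and strict convexity, $g=\bar g$. Hence $g(\tau)=\alpha\tau^+$ with $\alpha\ge c_0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main2}]
By Proposition \ref{geom}, only the dimension bound remains.

\smallskip

{\it Step 1: Porosity.} We claim that there is $\theta\in(0,1/2)$, depending only on $\eta$ and universal constants, with the following property. If $x\in F(u)$, $r\le1$ and $B_{4r}(x)\subset\Omega$, then
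\begin{equation}\label{porous}
B_{2\theta r}(y)\cap S_\eta(u)=\emptyset\quad\text{for some } y\in F(u)\cap B_{r/2}(x).
\end{equation}

Otherwise, after rescaling, there are minimizers $u_j$ in $B_4$ for which \eqref{porous} fails with $x=0\in F(u_j)$, $r=1$ and $\theta=1/j$. By Proposition \ref{geom} and Lemma \ref{compact}, a subsequence converges in $B_2$ to a minimizer with a free boundary point at $0$. We apply Lemma \ref{flatball} to this limit in $B_{1/2}$. We obtain $B_{2\rho}(z)\subset B_{1/2}$ and $\alpha\ge c_0$ such that, after a rotation, $\tilde u_j(x)=u_j(z+\rho x)/\rho$ satisfies
$$|\tilde u_j-\alpha x_n^+|<c_0\bar\ep/2\quad\text{in }B_2,\ \text{for large } j .$$
By \eqref{nondeg}, $\tilde u_j=0$ in $B_1\cap\{x_n<-\bar\ep/2\}$. Hence $\tilde u_j$ satisfies \eqref{flat}. By Theorem \ref{main1}, $S_\eta(u_j)$ does not meet $B_{\rho/2}(z)$, whereas $F(u_j)$ meets $B_{\rho/4}(z)$. For large $j$ this is a contradiction.

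\smallskip

{\it Step 2: Dimension.} Let $K\subset S_\eta(u)$ be compact. For small $r$, let
$$\mu(r)=\cH^{n-1}(F(u)\cap\{\dist(\cdot,K)<r\}).$$
Take a maximal family of disjoint balls of radius $r$ centered in $K$, and let $\nu(r)$ be their number. By Proposition \ref{geom}(d), $\mu(r)$ is comparable to $\nu(r)r^{n-1}$. By \eqref{porous}, each of these balls contains a ball $B_{\theta r}(y)$, $y\in F(u)$, at distance at least $\theta r$ from $K$. Therefore
$$\mu(r)-\mu(\theta r)\ge c\,\nu(r)(\theta r)^{n-1}\ge c\,\theta^{n-1}\mu(r).$$
Iterating, $\mu(r)=O(r^\vartheta)$ for some $\vartheta>0$ independent of $u$ and $K$. So $K$ is covered by $\nu(r)=O(r^{\vartheta+1-n})$ balls of radius $2r$, and the theorem follows.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main3}]
Mooney \cite{Mo} constructed a uniformly convex $H\in C^1(\R^4)$ and a nonlinear, one-homogeneous Lipschitz function $U$ on $\R^4$ that solves $\dv\nabla H(\nabla U)=0$ weakly. Adding the squares of the remaining variables to $H$, we regard both as defined on $\R^{n-1}$. Let $D$ be a closed ball containing the range of $\nabla U$. After multiplying $H$ by a constant and adding another one, we have for $k,l\in D$
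\begin{equation}\label{H}
H(l)\ge H(k)+\nabla H(k)\cdot(l-k)+\tfrac12|l-k|^2,\qquad H(k)\ge|k|^2 .
\end{equation}

For small $\ep>0$ and $k\in D$ define
$$\xi_k=(\ep k,1),\qquad a_k=\big(\ep\nabla H(k),\ 2+\ep^2(H(k)-k\cdot\nabla H(k))\big),$$
$$G_\ep(\xi)=\max_{k\in D}\big\{a_k\cdot\xi-1+\tfrac12|\xi-\xi_k|^2\big\}.$$
Then $G_\ep-\frac12|\xi|^2$ is convex. By \eqref{H},
$$G_\ep(\xi_k)=a_k\cdot\xi_k-1=1+\ep^2H(k)\ge|\xi_k|^2 .$$
Since $a_k=2e_n+O(\ep)$ and $\xi_k=e_n+O(\ep)$, we also have
$$G_\ep(\xi)\le|\xi|^2-\tfrac12|\xi-e_n|^2+C\ep(1+|\xi|).$$
Hence $\{G_\ep\ge|\xi|^2\}\subset B_{C\sqrt\ep}(e_n)$ and $G_\ep\le2|\xi|^2$.

Choose $\ep_j\to0$ and rotations $R_j$ such that the balls $B_{C\sqrt{\ep_j}}(R_je_n)$ are disjoint, and set
$$G(\xi)=\max\big\{|\xi|^2,\ \sup_jG_{\ep_j}(R_j^{-1}\xi)\big\}.$$
This integrand has the stated growth and convexity, so \eqref{convex} holds with $\omega(t)=t^2/12$.

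Fix $j$, let $\ep=\ep_j$, and use the coordinates given by $R_j$. Then $G(\xi)+1\ge a_k\cdot\xi$ for all $\xi$, with equality at $\xi=\xi_k$. Put
$$u(x)=(x_n+\ep U(x'))^+,\qquad a(x)=a_{\nabla U(x')} .$$
The field $a$ is bounded and divergence free. Every $g\ge0$ in $W^{1,2}_{\rm loc}$ satisfies $G(\nabla g)+\chi_{\{g>0\}}\ge a\cdot\nabla g$ a.e., with equality for $g=u$. As $\int a\cdot\nabla g$ depends only on the boundary values of $g$, the function $u$ is a minimizer. It satisfies \eqref{flat} with $\alpha=1$ for large $j$, and $F(u)$ is the graph of $-\ep U$.
\end{proof}

\begin{rem}\label{crystal}
Let $G(\xi)=\max_i\xi_i^2$ and $Q\equiv1$. The same calibration, with $a=2e_n$, shows that $(x_n-\phi(x'))^+$ is a minimizer for every $1$-Lipschitz $\phi$. Taking for $\phi$ a fine sawtooth, we see that Theorem \ref{main1} fails for $\eta<1$ if $G$ is merely convex.
\end{rem}

\appendix

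\section{Subgradients and examples of integrands}

The following lemma replaces the Euler--Lagrange equation when $G$ is not differentiable.

\begin{lem}\label{select}
Let $A\subset\R^n$ be measurable, $\zeta\in L^\infty(A;\R^n)$, and let $\mathcal T\subset L^1(A;\R^n)\times\R$ be convex. Suppose that $\int_AG'(\zeta;X)\ge\tau$ for all $(X,\tau)\in\mathcal T$. Then there is a measurable $a$, with $a\in\partial G(\zeta)$ a.e., such that $\int_Aa\cdot X\ge\tau$ for all $(X,\tau)\in\mathcal T$.
\end{lem}

\begin{proof}
The measurable selections of $\partial G(\zeta)$ form a convex, weakly$^*$ compact subset $\mathcal A$ of $L^\infty$. Since $G'(\zeta;X)=\max_{a\in\partial G(\zeta)}a\cdot X$, measurable selection gives $\int_AG'(\zeta;X)=\max_{a\in\mathcal A}\int_Aa\cdot X$. By the minimax theorem \cite{Si},
$$\max_{\mathcal A}\inf_{\mathcal T}\Big(\int_Aa\cdot X-\tau\Big)=\inf_{\mathcal T}\max_{\mathcal A}\Big(\int_Aa\cdot X-\tau\Big)\ge0 .\qedhere$$
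\end{proof}

We close with the examples. For $|\cdot|^p$, the left hand side of \eqref{convex} is at least
$$c|\xi-\zeta|^p\ \text{ if } p\ge2,\qquad c|\xi-\zeta|^2(|\xi|+|\zeta|)^{p-2}\ \text{ if } p<2 .$$
So \eqref{convex} holds, with $\omega(t)=ct^{\max(2,p)}$, for $G=|\xi|^p+f$ with any convex $f$ such that $0\le f\le C|\xi|^p$. Applying the same bounds to each coordinate, it holds for $G=\sum_i|\xi_i|^p$.

It also holds for the homogenized integrand
$$G(\xi)=\min_{\varphi\text{ periodic}}\int_{[0,1]^n}k(y)|\xi+\nabla\varphi|^p\,dy,\qquad\lambda\le k\le\Lambda .$$
Indeed, let $X$ and $Y$ be the optimal fields for $\xi$ and $\zeta$, and test the problem for $(\xi+\zeta)/2$ with $(X+Y)/2$. If $p\ge2$, the left hand side of \eqref{convex} is at least $c\|X-Y\|_{L^p}^p$. If $p<2$, it is at least $cM^{p-2}\|X-Y\|_{L^p}^2$ by H\"older's inequality. Finally, $\|X-Y\|_{L^p}\ge|\xi-\zeta|$ by Jensen's inequality.

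\end{document}
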